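\documentclass[12pt]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage{amssymb,amsmath}
\usepackage{times}
\usepackage[margin=3cm]{geometry}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
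\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title[Elements of order 11 in Tate-Shafarevich groups]
{Elements of order 11 in Tate-Shafarevich groups\\ of elliptic curves over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that infinitely many elliptic curves over $\Q$ have an element of order $11$ in their Tate-Shafarevich group, and that over $\Q(\sqrt{-3})$ the same is true for each prime $p$ with $5\leq p\leq 31$. The elements correspond to unramified extensions of $p$-division fields. An anticyclotomic height pairing shows that they are non-trivial, and no bound for the Mordell-Weil rank is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an elliptic curve over $\Q$, let $p$ be an odd prime, and put $L=\Q(A[p])$. An everywhere unramified class in the Selmer group $\Sel_p(A/\Q)$ restricts to a Galois equivariant homomorphism from the class group $\Cl_L$ to $A[p]$. In their search for a $\mathrm{GL}_2$ form of the Herbrand-Ribet theorem, Prasad and Shekhar \cite{PS} showed in this way that, under certain hypotheses on $A$ and $p$, the module $A[p]$ is a quotient of $\Cl_L$ as soon as the Tate-Shafarevich group $\Sh(A/\Q)$ contains $(\Z/p)^2$. They also point out that the argument is blind to the difference between $\Sh$ and rational points. They give two curves with the same $5$-torsion, for which the unramified extension is explained by $\Sh$ on one and by points on the other.

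For a given $p$ it is easy to write down infinitely many curves whose $p$-Selmer group is large on account of points. One knows much less about curves for which it is large on account of $\Sh$. The heuristics of Delaunay \cite{De} and of Bhargava, Kane, Lenstra, Poonen and Rains \cite{BKLPR} predict that $\Sh(A/\Q)[p]\neq 0$ for a positive proportion of all $A$, and numerical searches such as \cite{DS} turn up many individual examples. Infinite families are known for $p=2,3,5,7,13$ by the work of Cassels, B\"olling, Kramer, Fisher and Matsuno \cite{Ca, Bo, Kr, Fi, Ma}, who show that $\Sh[p]$ is even unbounded. These are the primes for which $X_0(p)$ has genus zero, and the constructions rest on rational $p$-isogenies. For other primes one lets the degree of the ground field grow with $p$, as in \cite{Kl, CS, BKLS}, or else the dimension of the abelian variety, as in \cite{SW}. A recent account is in the introduction of \cite{BC}.

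In the absence of an isogeny, the main source of elements of $\Sh$ is the theory of visibility of Cremona and Mazur \cite{CM} and of Agashe and Stein \cite{AS}. It moves the points of one abelian variety into the Selmer group of another, congruent to it modulo $p$. To conclude anything about $\Sh$ one then bounds the rank of the second variety. This is hard to do along the thin families in which the points are available. For example, Shiga \cite{Shg} appeals to the Bunyakovsky conjecture at this step, already for $p=3$.

In this paper we replace the bound for the rank by the calculation of a height pairing modulo $p$. The result is an unconditional construction for $p=11$ over $\Q$, and for all primes from $5$ to $31$ over one fixed quadratic field. To our knowledge, this is the first infinite family over $\Q$ for a prime outside the list $2,3,5,7,13$.

\section{Main question}

\begin{question}\label{ques}
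Let $k$ be a number field and $p$ a prime. Are there infinitely many elliptic curves $A$ over $k$ with $\Sh(A/k)[p]\neq 0$?
\end{question}

We do not settle this for all $p$. Over $\Q$ it remains unknown even whether infinitely many primes occur as orders of elements of $\Sh$. What we prove is the following.

\begin{theorem}\label{main}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $k=\Q$ and $p\in\{5,7,11,13\}$.
\item[(b)] $k=\Q(\sqrt{-3})$ and $p\in\{5,7,11,13,17,19,23,29,31\}$.
\end{enumerate}
Then there is a separable polynomial $D\in k[X]$ of degree $5$, with no zero in $\Z$, such that for every $n\in\Z$ the Tate-Shafarevich group over $k$ of
\[ A_n:\ y^2=x^3+D(n)^5 \]
has $(\Z/p)^2$ as a direct summand. The curves $A_n$ lie in infinitely many isogeny classes over $k$.
\end{theorem}

Together with the results quoted above, part (a) answers Question \ref{ques} over $\Q$ for every $p\leq 13$. By Weil restriction, part (b) gives infinitely many abelian surfaces over $\Q$ with an element of order $p$ in $\Sh$, for each of the primes listed. In \S\ref{classgroup} we shall see that the curves in (a) have no rational $p$-isogeny, and that the summand $(\Z/p)^2$ is accounted for by a quotient $A_n[p]\oplus A_n[p]$ of the class group of $\Q(A_n[p])$.

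Write $E_b$ for the curve $y^2=x^3+b$. The proof has four steps, which occupy the next four sections.
\begin{enumerate}
\item The curves $E_b$ and $E_{1/b}$ are congruent modulo $p$ over a dihedral field $H$ that does not depend on $b$. Modulo $p^2$ the congruence fails, by an anticyclotomic character $\lambda$.
\item Suitable points of $E_b(H)$ therefore give Selmer classes of $E_{1/b}$ over $k$. If such a class comes from $E_{1/b}(k)$, then the point lies in the kernel of the height pairing attached to $\lambda$.
\item Shioda's family of elliptic surfaces with Mordell-Weil lattice $\mathsf{E}_8$ supplies points of $E_b(H)$ with the required Galois action.
\item In this family, a local condition at one auxiliary prime changes the height pairing by a known non-zero amount. So the pairing does not always vanish.
\end{enumerate}

\section{A congruence between sextic twists}

We begin with notation that is kept throughout. Let $\zeta$ be a primitive cube root of unity, $K=\Q(\zeta)$, $\OO=\Z[\zeta]$ and $\theta=\zeta-\zeta^{-1}=\sqrt{-3}$. Fix a complex conjugation $\tau$ in the absolute Galois group $G_\Q$. The letter $k$ stands for $\Q$ or $K$, and $\kappa$ for a Kummer map modulo $p$. The ring $\OO$ acts on $E_b$, a sixth root of unity $z$ acting by $(x,y)\mapsto(z^{-2}x,z^{-3}y)$. We put $E=E_1$, a curve with good reduction outside $2$ and $3$.

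Let $p\geq 5$, and let $m$ be whichever of $p\pm1$ is divisible by $6$. The group $U$ of elements of norm $1$ in $(\OO/p)^\times$ is cyclic of order $m$. We identify it with its Teichm\"uller lift in $\OO_p=\OO\otimes\Z_p$. The Tate module $T_pE$ is free of rank one over $\OO_p$, and $G_K$ acts on it through a character $\psi:G_K\to\OO_p^\times$ unramified outside $6p$. Since $E$ has good reduction at $p$, the theory of complex multiplication shows that $\psi$ is surjective \cite[\S5]{Ru}. The character $\psi/\bar\psi$ has norm $1$, so we can define homomorphisms $\eta:G_K\to U$ and $\lambda:G_K\to\F_p$ by
\begin{equation}\label{etalambda}
\psi/\bar\psi\equiv\eta\cdot(1+p\theta\lambda) \pmod{p^2}.
\end{equation}
The map $(\eta,\lambda):G_K\to U\times\F_p$ is surjective. From $\psi(\tau\sigma\tau)=\overline{\psi(\sigma)}$ we get
\begin{equation}\label{anti}
\eta(\tau\sigma\tau)=\eta(\sigma)^{-1},\qquad \lambda(\tau\sigma\tau)=-\lambda(\sigma).
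\end{equation}
Let $H$ be the extension of $K$ cut out by $\eta$. Then $\Gal(H/\Q)=U\rtimes\langle\tau\rangle$ is dihedral of order $2m$, and $\lambda$ is non-zero on $G_H$.

Let $\iota$ denote the automorphism of $E[p^\infty]$ given by $\tau$. It is $\OO$-antilinear, and
\begin{equation}\label{iota}
\sigma\iota\sigma^{-1}=(\psi/\bar\psi)(\sigma)\,\iota \quad (\sigma\in G_K),\qquad \tau\iota\tau^{-1}=\iota .
\end{equation}
For $b\in k^\times$ choose $\beta$ with $\beta^6=b$, and consider the isomorphisms
\[ f:E_b\to E,\ (x,y)\mapsto(\beta^{-2}x,\beta^{-3}y),\qquad f':E_{1/b}\to E,\ (x,y)\mapsto(\beta^{2}x,\beta^{3}y). \]

\begin{lemma}\label{cong}
The antilinear isomorphism $j=f'^{-1}\iota f:E_b[p]\to E_{1/b}[p]$ satisfies $\sigma j\sigma^{-1}=\eta(\sigma)j$ for $\sigma\in G_K$. If $k=\Q$, it commutes with $\tau$.
\end{lemma}

\begin{proof}
Let $\sigma\in G_k$ and $z=\sigma\beta/\beta$. Conjugation by $\sigma$ takes $f$ to $zf$ and $f'$ to $z^{-1}f'$. Hence it takes $j$ to $f'^{-1}z(\sigma\iota\sigma^{-1})zf$. The two factors $z$ cancel, because $\sigma\iota\sigma^{-1}$ is antilinear and $z\bar z=1$. Now use \eqref{iota}.
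\end{proof}

For $p=5$ and $7$ the character $\eta$ is sextic and can be absorbed in a twist. Congruences of this kind over $\Q$, between $E_b$ and $E_{4/5b}$ and between $E_b$ and $E_{-28/b}$, are given by Cremona and Freitas \cite{CF}.

\section{Height pairing and Tate-Shafarevich group}

Fix a finite set $S$ of primes containing $2$, $3$ and $p$. Let $F$ be a number field containing $K$. Places $w$ of $F$ are always finite and are identified with normalised valuations. We write $w\mid S$ if $w$ lies over a prime in $S$, and $G_{F,S}$ for the Galois group of the maximal extension of $F$ unramified outside $S$.

Composing $\lambda$ with the local reciprocity map gives $\lambda_w:F_w^\times\to\F_p$. Up to a universal sign, $\lambda_w(a)$ is the invariant of $\lambda\cup\kappa(a)\in H^2(F_w,\mu_p)$. We have $\lambda_w(a)=w(a)\lambda(\Fr_w)$ for $w\nmid S$, and $\sum_w\lambda_w(a)=0$ for $a\in F^\times$. For $a\in F^\times$ put
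\[ \nu_F(a)=\sum_{w\nmid S}\max(0,w(a))\,\lambda(\Fr_w)\in\F_p . \]

We shall use a version modulo $p$ of the height pairing of Mazur and Tate \cite{MT}. Regard $E$ as an elliptic curve over $\Z[1/6]$, and let $\LL$ be the line bundle of the zero section $O$. Let $\BB$ be the $\Gm$-torsor on $E\times E$ of trivialisations of $\mathrm{sum}^*\LL\otimes\mathrm{pr}_1^*\LL^{-1}\otimes\mathrm{pr}_2^*\LL^{-1}$, rigidified at the origin. It is a symmetric biextension. Write $[p]_1$ and $[p]_2$ for multiplication by $p$ in its two partial group laws.

Let $P,Q\in E(F)$ be divisible by $p$ in $E(F_w)$ for all $w\mid S$, and choose $z\in\BB(F)$ above $(P,Q)$. We define $a_w\in F_w^\times$ as follows.
\begin{itemize}
\item For $w\nmid S$ we ask that $a_w^{-1}z$ be integral. This determines $a_w$ up to a unit.
\item For $w\mid S$ we ask that $a_w^{-1}z\in[p]_1[p]_2\BB(F_w)$. This determines $a_w$ up to a $p$-th power. Indeed, if $e\in\BB(F_w)$ lies above $(T,Q')$ with $pT=O$, then $[p]_1e$ is a scalar and $[p]_2[p]_1e$ is its $p$-th power. The same holds with the variables exchanged.
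\end{itemize}
Put
\[ \langle P,Q\rangle=\sum_w\lambda_w(a_w). \]
By reciprocity this does not depend on $z$. The classes of the $a_w$ are multiplicative for both group laws, so the pairing is bilinear, and it is symmetric because $\BB$ is.

For $w$ above a prime $\ell$, let $|\cdot|_w$ be the absolute value extending that of $\Q_\ell$.

\begin{lemma}\label{formula}
There is a constant $C\geq1$, depending only on $p$ and $S$, with the following property. If $P\in E(F)\smallsetminus\{O\}$ and $|x(P)|_w>C$ for all $w\mid S$, then $P\in pE(F_w)$ for all $w\mid S$, and
\[ \langle P,P\rangle=\nu_F(x(P)). \]
\end{lemma}

\begin{proof}
On the diagonal, the line bundle of $\BB$ is $[2]^*\LL\otimes\LL^{-2}\cong\LL^2$, which is generated by its sections $1$ and $x$. Let $e$ be the section $x$. It is a generator along $O$, and we scale the isomorphism by a unit of $\Z[1/6]$ so that $e(O)=1$. Take $z=e(P)$. For $w\nmid S$ we get $w(a_w)=\max(0,w(x(P)))$.

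The morphism $[p]_1[p]_2:\BB\to\BB$ is \'etale over $\Q$ and fixes the point $1$ above $(O,O)$. For each $\ell\in S$ it therefore has a local inverse there, given by power series over $\Q_\ell$ converging on some polydisc. If $C$ is large, $e(P)$ lies in this polydisc for every $w$ above $\ell$. Then $P\in pE(F_w)$, and we may take $a_w=1$.
\end{proof}

We call the points in this lemma, together with $O$, \emph{small}. They are defined by balls in formal groups, so they form an $\OO$-submodule of $E(F)$.

The next lemma is an instance of the principle that height pairings are Bockstein maps, for which see \cite{Ne} and \cite{BM}. We give a direct proof. Note that if $F\supset H$, then $\iota$ is an automorphism of the $G_F$-module $E[p]$, though not of $E[p^2]$.

\begin{lemma}\label{vanish}
Let $F\supset H$, and let $P\in E(F)$ be small. If $\iota_*\kappa(P)$ is in the image of
\[ p:H^1(G_{F,S},E[p^2])\longrightarrow H^1(G_{F,S},E[p]), \]
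then $\langle P,Q\rangle=0$ for every small $Q\in E(F)$.
\end{lemma}

\begin{proof}
Let $c_2:G_{F,S}\to E[p^2]$ be a Kummer cocycle of $P$, so that $c=pc_2$ represents $\kappa(P)$. By hypothesis there is a cocycle $c_2':G_{F,S}\to E[p^2]$ with $pc_2'=\iota c$. For $\sigma\in G_F$, equations \eqref{etalambda} and \eqref{iota} give $\sigma\iota-\iota\sigma=p\theta\lambda(\sigma)\iota\sigma$ on $E[p^2]$. Hence
\[ d(\iota c_2-c_2')(\sigma,\sigma')=(\sigma\iota-\iota\sigma)c_2(\sigma')=\theta\iota\big(\lambda(\sigma)\,\sigma c(\sigma')\big). \]
The cochain $\iota c_2-c_2'$ takes values in $E[p]$, and $\theta\iota$ is an automorphism of this Galois module. Thus $\lambda\cup c=d\gamma$ for some cochain $\gamma:G_{F,S}\to E[p]$.

The restriction $G$ of $\BB$ to $E\times\{Q\}$ is an extension of $E$ by $\Gm$ over the $S$-integers of $F$. It gives an exact sequence of $G_{F,S}$-modules
\begin{equation}\label{ext}
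0\longrightarrow\mu_p\longrightarrow G[p]\longrightarrow E[p]\longrightarrow0 .
\end{equation}
Let $z\in G(F)$ and $a_w$ be as in the definition of $\langle P,Q\rangle$. Choose a Kummer cocycle $\tilde c:G_F\to G[p]$ of $z$ lifting $c$, and a cochain $\tilde\gamma:G_{F,S}\to G[p]$ lifting $\gamma$. Then
\[ \delta=\lambda\cup\tilde c-d\tilde\gamma \]
is a $2$-cocycle of $G_F$ with values in $\mu_p$. We claim that its class at every place $w$ is $\lambda\cup\kappa(a_w)$. Since the local invariants of $\delta$ add up to zero, and $F$ is totally complex, this will prove the lemma.

If $w\nmid S$, then $a_w^{-1}z$ is integral. So at $w$ the cocycle $\tilde c$ is the sum of a Kummer cocycle of $a_w$ and an unramified cocycle $\tilde c_0$. The $\mu_p$-valued cocycle $\lambda\cup\tilde c_0-d\tilde\gamma$ is inflated from $\widehat\Z$, and is therefore a coboundary.

If $w\mid S$, then $Q\in pE(F_w)$, so \eqref{ext} splits over $F_w$. Let $r:G[p]\to\mu_p$ be an equivariant retraction. Then $\delta=r\delta$ is cohomologous to $\lambda\cup r\tilde c$. As $a_w^{-1}z\in pG(F_w)$, the class of $r\tilde c$ is $\kappa(a_w)$.
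\end{proof}

Now let $\Lambda$ be a finitely generated $\OO$-module with a semilinear action of $\Gal(H/k)$, and put
\begin{equation}\label{N}
N=\{P\in\Lambda/p\Lambda\ :\ \sigma P=\eta(\sigma)P\ \text{ for all }\sigma\in\Gal(H/K)\}.
\end{equation}
If $k=\Q$, then $\tau$ preserves $N$, and $N=N^\tau\oplus\theta N^\tau$. Given $b\in k^\times$ and a homomorphism $\phi:\Lambda\to E_b(H)$, we write
\[ \xi(P)=x(\phi P)^3/b,\qquad h(P)=\nu_H(\xi(P)), \]
with the convention that $h(P)=0$ if $\phi P=O$.

\begin{theorem}\label{criterion}
Assume that:
\begin{enumerate}
\item[(a)] $\phi$ is $\OO$-linear and commutes with $\Gal(H/k)$.
\item[(b)] $\Lambda$ is generated by elements $P$ with $|\xi(P)|_w>C^3$ for all places $w\mid S$ of $H$.
\end{enumerate}
Then $h$ is a quadratic form on $\Lambda/p\Lambda$. If $h$ is not identically zero on $N$, then $\Sel_p(E_{1/b}/k)$ contains a subgroup isomorphic to $(\Z/p)^2$ which consists of everywhere unramified classes and maps isomorphically onto a direct summand of $\Sh(E_{1/b}/k)$.
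\end{theorem}

\begin{proof}
Let $F=H(\beta)$, a Galois extension of $k$ of degree prime to $p$. Since $\xi(P)=x(f\phi P)^3$, all the points $f\phi P\in E(F)$ are small. We pull the pairing back to $\Lambda/p\Lambda$ by $f\phi$. Lemma \ref{formula} gives
\[ 3\langle P,P\rangle=\nu_F(\xi(P))=[F:H]\,h(P), \]
so $h$ is a quadratic form. We have $h(\zeta P)=h(P)$, and hence $\langle\theta P,Q\rangle=-\langle P,\theta Q\rangle$. If $k=\Q$, then also $h(\tau P)=-h(P)$, by \eqref{anti}.

Put $N_K=N$ and $N_\Q=N^\tau$. For $P\in N_k$, the class $j_*\kappa(\phi P)\in H^1(H,E_{1/b}[p])$ is invariant under $\Gal(H/k)$. This follows from Lemma \ref{cong}, because $j$ is antilinear and $\eta\bar\eta=1$. As $p\nmid[H:k]$, the class descends uniquely to
\[ c(P)\in H^1(k,E_{1/b}[p]). \]
Over $F$, the isomorphism $f'$ takes $c(P)$ to $\iota_*\kappa(f\phi P)$. This class is zero at the places above $S$. It is unramified at the other places, where $E$ has good reduction. So it lies in $\Sel_p(E/F)$. All local degrees of $F/k$ are prime to $p$, and therefore $c(P)$ itself is everywhere unramified and lies in $\Sel_p(E_{1/b}/k)$.

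Write $\Sh=\Sh(E_{1/b}/k)$. If the image of $c(P)$ in $\Sh$ lies in $p\Sh$, then $c(P)$ lifts to the $p^2$-Selmer group. Restricting to $F$ and applying Lemma \ref{vanish}, we find that $P$ is in the kernel of the pairing. It is thus enough to find a plane in $N_k$ meeting this kernel trivially. The image of such a plane injects into the vector space $\Sh/p\Sh$, and so is a direct summand of $\Sh$.

If $k=K$, take $P\in N$ with $h(P)\neq0$. Then $P$ and $\theta P$ are orthogonal and $h(\theta P)=3h(P)$, so they span such a plane. If $k=\Q$, then $h$ vanishes on $N^\tau$ and on $\theta N^\tau$. Hence there are $P,Q\in N^\tau$ with $\langle P,\theta Q\rangle\neq0$. The form $\langle\,\cdot\,,\theta\,\cdot\,\rangle$ is alternating, so $P$ and $Q$ span a plane on which it is non-degenerate.
\end{proof}

\section{Points over the dihedral field}

From now on $\Lambda$ is the root lattice $\mathsf{E}_8$, with inner product $(\ ,\ )$, set of roots $\Phi$ and Weyl group $W$. We first make it a Galois module.

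\begin{lemma}\label{weyl}
Let $5\leq p\leq31$. There are an $\OO$-module structure on $\Lambda$ and a semilinear action of $\Gal(H/\Q)$, with $\zeta$ and $\Gal(H/\Q)$ acting through $W$, for which the module $N$ of \eqref{N} is free over $\OO/p$ of positive rank. If $p\leq13$, the rank is at least $2$.
\end{lemma}

\begin{proof}
We have $m\in\{6,12,18,24,30\}$. Choose a generator $z$ of $U$ with $z^{m/3}=\zeta$, and let $\Psi_m$ be the $m$-th cyclotomic polynomial. Sending $X$ to $z$ identifies $\OO/p$ with a direct factor of the \'etale algebra $\F_p[X]/(\Psi_m)$.

We use two facts about Weyl groups. If $d$ divides one of the degrees of the group, then some element has a primitive $d$-th root of unity as an eigenvalue \cite[Theorem 3.4]{Sp}. Every element is a product of two involutions \cite{Car}, and so is inverted by an involution.

Suppose $m\neq18$. Since $24$ and $30$ are degrees of $W$, there are elements with characteristic polynomials $\Psi_{24}$ and $\Psi_{30}$. A power $\rho$ of one of these has minimal polynomial $\Psi_m$. Let $\zeta$ act as $\rho^{m/3}$, let $z\in U=\Gal(H/K)$ act as $\rho$, and let $\tau$ act as an involution inverting $\rho$. The module $\Lambda/p\Lambda$ is free of rank $8/\deg\Psi_m$ over $\F_p[X]/(\Psi_m)$, and $N$ is its component at the factor $\OO/p$. The rank is $4,2,1,1$ for $m=6,12,24,30$.

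If $m=18$, we use the sublattice $\mathsf{E}_6\oplus\mathsf{A}_2$, which has index $3$. Take $\rho_1\in W(\mathsf{E}_6)$ with characteristic polynomial $\Psi_9$ and $\rho_2\in W(\mathsf{A}_2)$ of order $3$. Let $z$ act as $\rho=-\rho_1$, let $\zeta$ act as $\rho^6\rho_2$, and let $\tau$ act as an involution in $W(\mathsf{E}_6)\times W(\mathsf{A}_2)$ inverting $\rho_1$ and $\rho_2$. As before, $\mathsf{E}_6$ contributes a free module of rank one to $N$. The summand $\mathsf{A}_2$, where $\rho=-1$, contributes nothing.
\end{proof}

We fix these structures. Let $R$ be the ring of polynomial functions over $\Q$ on the space of homomorphisms $u:\Lambda\to\A^1$, and let $u_P\in R$ be the linear form $u\mapsto u(P)$. The group $W$ acts on $R$, with $\rho(u_P)=u_{\rho P}$.

\begin{theorem}[{Shioda \cite[Theorem $(E_8)$ and \S8]{Shi}}]\label{shioda}
There are homogeneous generators $I_d$ of $R^W$, of degrees $d=2,8,12,14,18,20,24,30$, such that the elliptic curve
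\begin{equation}\label{family}
\begin{gathered}
y^2=x^3+(I_2t^3+I_8t^2+I_{14}t+I_{20})\,x+q,\\
q=t^5+I_{12}t^3+I_{18}t^2+I_{24}t+I_{30},
\end{gathered}
\end{equation}
has the following properties. There is a $W$-equivariant isomorphism $P\mapsto(x_P,y_P)$ from $\Lambda$ onto its group of points over $\mathrm{Frac}(R)(t)$. The value of $tx_P/y_P$ at $t=\infty$ is $u_P$. For $P\in\Phi$, the coordinates $x_P$ and $y_P$ are polynomials in $t$ with leading terms $u_P^{-2}t^2$ and $u_P^{-3}t^3$.
\end{theorem}

\begin{lemma}\label{integral}
For $P\in\Phi$, the monic polynomials $X_P=u_P^2x_P$ and $Y_P=u_P^3y_P$ lie in $R[t]$. If $t$ is given degree $6$, they are homogeneous of degrees $12$ and $18$.
\end{lemma}

\begin{proof}
Let $\pi$ be a prime element of $R$, put $s=1/t$, and let $R'$ be the localisation of $R[s]$ at $(\pi,s)$. In the coordinates $x'=s^2x$, $y'=s^3y$, equation \eqref{family} defines a projective Weierstrass cubic over $R'$ with closed fibre $y'^2=x'^3$. This scheme is regular, because the equation has the linear term $s$ at the cusp. So the closure of the point $(x_P,y_P)$ is a Cartier divisor. Its line bundle has degree one on each fibre, and the fibres are integral of arithmetic genus one. Its direct image is therefore free of rank one and compatible with base change. The zero locus of a generator is a section through the smooth locus which extends the point.

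The smooth locus of the closed fibre lies in the chart with coordinates $x'/y'$ and $1/y'$. Hence $1/(s^3y_P)\in R'$. This element is congruent to $u_P^3$ modulo $s$, so its order at $\pi$ is at most that of $u_P^3$. Thus $Y_P$ is integral at every $\pi$, and $Y_P\in R[t]$. By \eqref{family}, $X_P$ is integral over $R[t]$, and so lies in it.

For $a\in\Q^\times$, the pair $(a^{-10}x_P(au,a^6t),\,a^{-15}y_P(au,a^6t))$ is a point of \eqref{family} with the same leading terms as $(x_P,y_P)$. The two points are equal, since $P\mapsto u_P$ is injective.
\end{proof}

Let $V\cong\A^4_K$ be the space of those $u$ which are $\OO$-linear. On $V$, multiplication by $\zeta$ is induced by an element of $W$. Therefore $I_2$, $I_8$, $I_{14}$ and $I_{20}$ vanish on $V$, and in $K[V][t]$ we have
\begin{equation}\label{XY}
Y_P^2=X_P^3+u_P^6\,q,\qquad X_{\zeta P}=X_P,\qquad Y_{\zeta P}=Y_P\qquad(P\in\Phi).
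\end{equation}
The remaining four invariants define a finite map $V\to\A^4$, so they are algebraically independent on $V$, and $q$ is separable over $K(V)$. By \eqref{XY}, the square of any common prime factor of $X_P$ and $q$ would divide $q$. As $X_P$ is monic, it follows that \emph{$X_P$ and $u_P^6q$ are coprime in $K[V][t]$}.

Let $(u,t)$ be a point of $V\times\A^1$ over an extension of $K$, at which $q$ and all $u_P$ with $P\in\Phi$ are non-zero. The curve \eqref{family} has good reduction there, the points attached to roots are integral, and the roots generate $\Lambda$. Specialisation therefore gives a homomorphism
\begin{equation}\label{phi}
\phi:\Lambda\to E_{q(u,t)},\qquad \phi(P)=\big(X_P/u_P^2,\ Y_P/u_P^3\big)\quad(P\in\Phi),
\end{equation}
which is $\OO$-linear by \eqref{XY}. At the generic point of $V\times\A^1$ it is injective, since reduction at $t=\infty$ sends $\phi(P)$ to $u_P$ in the additive group.

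Finally, let $V_k$ be the set of $u\in V(H)$ with $u(\sigma P)=\sigma u(P)$ for all $\sigma\in\Gal(H/k)$. By Galois descent, $V_k$ is a $k$-vector space and $V_k\otimes_kH=V(H)$. For $u\in V_k$ and $t\in k$, the $W$-equivariance in Theorem \ref{shioda} gives
\begin{equation}\label{equiv}
q(u,t)\in k,\qquad \sigma X_P(u,t)=X_{\sigma P}(u,t),\qquad \sigma Y_P(u,t)=Y_{\sigma P}(u,t).
\end{equation}
So at such a point $\phi$ satisfies hypothesis (a) of Theorem \ref{criterion}, with $b=q(u,t)$.

\section{Varying the height}

For a root $P$ we have $\xi(P)=X_P^3/(u_P^6q)$. To compute $h(P)$ we must know how much cancels in this fraction at each place. For a valuation $v$ we accordingly put
\begin{equation}\label{gv}
g_v(P)=\min\big(v(X_P^3),\,v(u_P^6q)\big)\qquad(P\in\Phi).
\end{equation}
We study this first for valuations of the function field.

It will be used repeatedly that \emph{a quadratic form on $\Lambda\otimes\Q$ or $\Lambda/p\Lambda$ is determined by its values on $\Phi$}. Indeed, the sum of the simple roots along any path in the Dynkin diagram is a root. By induction on the length of the path, these values determine the product of any two simple roots.

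\begin{lemma}\label{quadratic}
Let $v$ be a discrete valuation of $K(V)(t)$ which is trivial on $K$. Then $g_v$ extends to a $\zeta$-invariant quadratic form $\Lambda\to\Z$.
\end{lemma}

\begin{proof}
We work at the generic point, and write $(x_P,y_P)$ for $\phi(P)$. For $P\neq0$ let $d_P\in K[V][t]$ be the denominator of $\xi(P)=x_P^3/q$ in lowest terms. Put
\[ e_v(P)=\max(0,-v(\xi(P))),\qquad g_v(P)=v(d_P)-e_v(P),\qquad g_v(0)=0. \]
This agrees with \eqref{gv} on $\Phi$, and is invariant under $\OO^\times$.

Extend $v$ to the field obtained by adjoining $q^{1/6}$. Then $e_v(P)/6$ is the N\'eron local height of the point $f\phi P$ on the constant curve $E$. For $P,Q,P\pm Q\neq0$, the quasi-parallelogram law and the duplication formula \cite[Chapter VI]{Si} read
\begin{align*}
e_v(P+Q)+e_v(P-Q)-2e_v(P)-2e_v(Q)&=v\big((x_P-x_Q)^6/q^2\big),\\
e_v(2P)-4e_v(P)&=v\big(y_P^6/q^3\big).
\end{align*}
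If $v$ comes from a prime element of $K[V][t]$, then $e_v(P)=v(d_P)$. So, up to factors in $K^\times$, we have
\[ \frac{d_{P+Q}\,d_{P-Q}}{d_P^2\,d_Q^2}=\frac{(x_P-x_Q)^6}{q^2},\qquad \frac{d_{2P}}{d_P^4}=\frac{y_P^6}{q^3}. \]
Applying an arbitrary $v$ and subtracting, we see that $g_v$ satisfies the parallelogram law.
\end{proof}

We need two kinds of valuations. The first is $v_\infty=-\deg_t$. For the second, let $\alpha\in\Phi$. Modulo $u_\alpha$ we have $Y_\alpha^2=X_\alpha^3$, so $X_\alpha\equiv(t-t_\alpha)^2$, where $-2t_\alpha\in K[V]$ is the coefficient of $t$ in $X_\alpha$. Define
\[ v_\alpha\Big(\sum_i a_i(t-t_\alpha)^i\Big)=\min_i\big(6\,\mathrm{ord}_{u_\alpha}(a_i)+i\big)\qquad(a_i\in K[V]). \]

\begin{prop}\label{span}
The forms $g_{v_\infty}$ and $g_{v_\alpha}$, for $\alpha\in\Phi$, span the space of $\zeta$-invariant quadratic forms on $\Lambda/p\Lambda$.
\end{prop}

\begin{proof}
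The form $g_{v_\infty}$ equals $-6$ on every root, so $g_{v_\infty}(P)=-3(P,P)$.

Let $v=v_\alpha$. We have $v(X_\alpha)=2$, so $g_v(\alpha)=6$. The roots orthogonal to $\OO\alpha\cong\mathsf{A}_2$ form a root system of type $\mathsf{E}_6$. Let $\alpha'$ be one of them, and put $a=g_v(\alpha')$. Since $v(u_{\alpha'})=0$ and $v(q)\leq5$, we have $0\leq a\leq5$. Moreover $a\neq1$, for otherwise $v(X_{\alpha'})>0$ and $v(q)=1$, and \eqref{XY} would give $2v(Y_{\alpha'})=1$. Hence $6-a$ is prime to $p$.

The product of the reflections in $\alpha'$ and $\zeta\alpha'$ acts as $\zeta^{\pm1}$ on $K\alpha'$ and trivially on the orthogonal complement. It is thus an $\OO$-linear element of $W$ fixing $\alpha$. So it acts on $K[V][t]$, and preserves $v$ and $g_v$. Write $g_v(P)=(TP,P)$, with $T$ a self-adjoint $K$-linear operator on $\Lambda\otimes\Q$. Then $T$ commutes with this element of $W$, so it preserves $K\alpha'$ and acts there by a rational scalar. This holds for every $\alpha'$. Since $\mathsf{E}_6$ is irreducible, $T$ is a scalar on the orthogonal complement of $K\alpha$, and then also on $K\alpha$. Comparing values at $\alpha'$ and $\alpha$, we get
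\[ g_v(P)=\frac a2\,(P,P)+\frac{6-a}{6}\sum_{i=0}^2(P,\zeta^i\alpha)^2 . \]

The span in question therefore contains the forms $\sum_i(P,\zeta^i\alpha)^2$. No non-zero quadratic form vanishes on $\Phi$, and $\Lambda$ is unimodular. By duality, the squares $(P,\alpha)^2$ span all quadratic forms on $\Lambda/p\Lambda$. Averaging over the powers of $\zeta$ finishes the proof.
\end{proof}

From now on $k$ and $p$ are as in Theorem \ref{main}. Let $\sgn$ be the quadratic character of $K/\Q$. For a quadratic form $g$ on $\Lambda/p\Lambda$ put
\[ g^\natural(P)=\sum_{\sigma\in\Gal(H/k)}\sgn(\sigma)\,g(\sigma^{-1}P). \]

\begin{cor}\label{choice}
For some $v\in\{v_\infty\}\cup\{v_\alpha:\alpha\in\Phi\}$, the form $g_v^\natural$ is not identically zero on $N$.
\end{cor}

\begin{proof}
By Proposition \ref{span}, it is enough to find any $\zeta$-invariant $g$ with $g^\natural|_N\neq0$. Such a form satisfies $g(zP)=z\bar z\,g(P)$ for $z\in\OO/p$. So for $P\in N$ we have $g^\natural(P)=m\,g(P)$ if $k=K$, and $g^\natural(P)=m\,(g(P)-g(\tau P))$ if $k=\Q$.

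Choose an $\OO/p$-basis $P_1,P_2,\dots$ of $N$, lying in $N^\tau$ if $k=\Q$. Extend the coordinate functions to $\OO$-linear maps $z_i:\Lambda/p\Lambda\to\OO/p$. If $k=K$, take $g=z_1\bar z_1$. If $k=\Q$, the rank of $N$ is at least $2$ by Lemma \ref{weyl}, and we take $g=(z_1\bar z_2-\bar z_1z_2)/\theta$. Then $g^\natural(\theta P_1+P_2)=4m\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $v$ as in Corollary \ref{choice}. For a place $w$ of $H$ and a point $(u,t)$ over $H_w$, let $g_w(u,t;P)$ be the quantity \eqref{gv}, formed with the values of the polynomials at $(u,t)$. It is locally constant in $(u,t)$ wherever it is finite.

\emph{Choice of a prime.} Since $\lambda$ is non-zero on $G_H$, the Chebotarev density theorem gives arbitrarily large primes $\ell$ which split completely in $H$ and lie under a place $w_0$ with $\lambda(\Fr_{w_0})\neq0$. We claim that if $\ell$ is large enough, there are $u_0\in V(H_{w_0})$ and $t_0,t_1\in H_{w_0}=\Q_\ell$ such that
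\begin{equation}\label{local}
g_{w_0}(u_0,t_0;P)=0,\qquad g_{w_0}(u_0,t_1;P)=g_v(P)\qquad(P\in\Phi).
\end{equation}
Only finitely many fixed polynomials occur in what follows. We may assume that their coefficients are $\ell$-integral, in coordinates on $V$ given by an $\OO$-basis of $\Lambda$.

If $v=v_\infty$, take any integral $u_0$, and $t_1=1/\ell$. If $v=v_\alpha$, expand $q$ and each $X_P$ as $\sum a_i(t-t_\alpha)^i$. These polynomials are monic of degree at most $5$, so the value of $v$ on each is the least $i$ with $u_\alpha\nmid a_i$. For large $\ell$ there is an integral $u_0$ with $w_0(u_0(\alpha))=6$ at which these particular coefficients $a_i$, and the forms $u_P$ for roots $P\notin\OO\alpha$, are all units. Put $t_1=t_\alpha(u_0)+\ell$. Then $q$, $X_P$ and $u_P$ have the same valuations at $(u_0,t_1)$ as they have under $v$.

In both cases we take for $t_0$ an integer at which all the quadratic polynomials $X_P(u_0,t)$ are units, which is possible once $\ell>480$. This proves \eqref{local}.

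Let $\mathfrak l$ be the prime of $k$ under $w_0$. If $k=K$, there is a second prime $\bar{\mathfrak l}$ above $\ell$. We fix a place of $H$ above it, and choose there in the same way an integral point $(u',t')$ at which all $X_P$ are units. If $k=\Q$, the conditions at $\bar{\mathfrak l}$ below are to be omitted.

\emph{Choice of $u$ and $S$.} We have $V_k\otimes_kk_{\mathfrak l}=V(H_{w_0})$, and similarly at $\bar{\mathfrak l}$. By weak approximation there is $u\in V_k$ so close to $u_0$ and $u'$ that it can replace them in \eqref{local} and in the condition at $\bar{\mathfrak l}$. We can also arrange that the numbers $u_P$, the resultants of $X_P(u,t)$ and $q(u,t)$ for $P\in\Phi$, and the discriminant of $q(u,t)$ are all non-zero.

Choose a finite set $S$ containing $2$, $3$ and $p$, but not $\ell$, such that at every $w\nmid S\cup\{\ell\}$ the polynomials $X_P(u,t)$ and $q(u,t)$ have integral coefficients, and the $u_P$ and the resultants are units. At such a place, $g_w(u,t;P)=0$ for all integral $t$. Let $C$ be the constant of Lemma \ref{formula} for this $S$.

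\emph{Choice of $t$.} For $P\in\Phi$, the function $\xi(P)=X_P^3/(u_P^6q)$ has a pole at $t=\infty$. For each prime $\mathfrak q\mid S$ of $k$ we can therefore find a ball $\Omega_{\mathfrak q}\subset k_{\mathfrak q}$ on which, for all $w\mid\mathfrak q$ and $P\in\Phi$,
\[ q(u,t)\neq0,\qquad|\xi(P)|_w>C^3,\qquad X_P(u,t)\ \text{ is constant modulo }H_w^{\times p}. \]
For $i=0,1$, let $\mathcal T_i$ be the set of $t\in k$ which lie in every $\Omega_{\mathfrak q}$, lie in a sufficiently small ball about $t_i$ at $\mathfrak l$ and about $t'$ at $\bar{\mathfrak l}$, and are integral at all other primes. By the Chinese remainder theorem $\mathcal T_i$ is non-empty. It is stable under translation by $M\Z$, for some integer $M>0$.

\emph{Comparison of heights.} For $t\in\mathcal T_i$, the map \eqref{phi} satisfies hypotheses (a) and (b) of Theorem \ref{criterion}. Let $P\in\Phi$. At each place we have
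\[ \max(0,w(\xi(P)))=3w(X_P(u,t))-g_w(u,t;P). \]
Applying the reciprocity law to $X_P(u,t)\in H^\times$, we obtain
\[ h(P)=-3\sum_{w\mid S}\lambda_w(X_P(u,t))-\sum_{w\mid\ell}\lambda(\Fr_w)\,g_w(u,t;P). \]
The first sum is the same for all $t\in\mathcal T_0\cup\mathcal T_1$. For $\sigma\in\Gal(H/k)$, equations \eqref{equiv} and \eqref{anti} give
\[ g_{\sigma w}(u,t;P)=g_w(u,t;\sigma^{-1}P),\qquad\lambda(\Fr_{\sigma w})=\sgn(\sigma)\lambda(\Fr_w). \]
By \eqref{local}, the second sum is therefore $0$ for $t\in\mathcal T_0$, and is $\lambda(\Fr_{w_0})g_v^\natural(P)$ for $t\in\mathcal T_1$.

Since quadratic forms are determined by their values on roots, all $t\in\mathcal T_i$ give the same form $h_i$ on $\Lambda/p\Lambda$, and
\[ h_0-h_1=\lambda(\Fr_{w_0})\,g_v^\natural . \]
The right side is non-zero on $N$. Hence so is $h_i$, for at least one $i$. Pick $t_*\in\mathcal T_i$ and put
\[ D(X)=q(u,\,t_*+MX). \]
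This is a separable quintic with no zero in $\Z$. For $b=D(n)$ we have $A_n\cong E_{1/b}$, and Theorem \ref{criterion} gives the required direct summand.

Finally, $D$ has a simple root modulo infinitely many primes of $k$ of degree one. All but finitely many of these divide some $D(n)$ exactly once, and are then primes of bad reduction for $A_n$. So the $A_n$ lie in infinitely many isogeny classes.
\end{proof}

\section{The class group}\label{classgroup}

We return to the relation with class groups studied in \cite{PS}. Our curves have complex multiplication, so the Galois group of the division field lies in the normaliser of a Cartan subgroup of $\mathrm{GL}_2(\F_p)$.

\begin{cor}
Let $p\in\{5,7,11,13\}$, let $A$ be one of the curves $A_n$ over $\Q$ constructed above, and let $L=\Q(A[p])$. Then $A[p]$ is absolutely irreducible, and $A[p]\oplus A[p]$ is a quotient of $\Cl_L$ as a $\Gal(L/\Q)$-module. Every non-zero class in $H^1(\Q,A[p])$ whose restriction to $L$ factors through this quotient gives a non-trivial element of $\Sh(A/\Q)$.
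\end{cor}

\begin{proof}
The group $G_K$ acts on $A[p]$ by $\psi\chi$, where $\chi^6=1$. The ratio of this character to its conjugate is $\eta\chi^2$, which is non-trivial because $\eta^3\neq1$. So over $\overline\F_p$ the $G_K$-module $A[p]$ is a sum of two distinct characters, and $\tau$ exchanges them. This proves absolute irreducibility.

The degree of $L$ divides $2\,\#(\OO/p)^\times$, which is prime to $p$. Restriction to $L$ therefore embeds the subgroup $(\Z/p)^2$ of Theorem \ref{criterion} in $\Hom_{\Gal(L/\Q)}(\Cl_L,A[p])$. By absolute irreducibility, a basis of this subgroup defines a surjection $\Cl_L\to A[p]\oplus A[p]$, and the equivariant maps to $A[p]$ that factor through it are exactly the elements of the subgroup. The subgroup injects into $\Sh(A/\Q)$.
\end{proof}

\begin{remark}
Theorem \ref{criterion} is valid for every $p\geq5$. The bounds on $p$ in Theorem \ref{main} come only from Lemma \ref{weyl}, that is, from the supply of points. Over $K$ one copy of $\eta$ in $\Lambda/p\Lambda$ is enough. Over $\Q$ the relevant pairing is alternating and two copies are needed, which a lattice of rank $8$ can hold only for $m\leq12$. For $p=17,19,23,29,31$ the construction still attaches a Selmer class over $\Q$ to a generator of $N^\tau$, but we have not been able to show that its image in $\Sh$ is non-trivial.
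\end{remark}

\end{document}
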